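\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{mathptmx}

\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Natural}{\mathbb{N}}
\newcommand{\PP}{{\cal P}}
\newcommand{\EE}{{\cal E}}
\newcommand{\NN}{{\cal N}}
\newcommand{\DD}{{\cal D}}
\newcommand{\I}{{\rm I}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand\qed{\hfill\hbox{\rlap{$\sqcap$}$\sqcup$}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{The tricritical point of the random $(2+p)$-sat model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the random $(2+p)$-sat model, a fraction $p$ of the clauses have length three and the rest have length two. Up to some critical value $p_c$, the long clauses have no effect on satisfiability, and a long-standing conjecture states that $p_c=2/5$. We prove an exact variational formula for $p_c$ in terms of the ratio of two cubic functionals of the M\'ezard-Parisi type, and we show that $0.4<p_c<0.4064$. In particular, the conjecture is false. The formula is obtained by excluding nontrivial solutions of the cavity equations, with any number of steps of replica symmetry breaking, below the proposed value. The strict lower bound comes from an algorithm that looks ahead on many scales.
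\end{abstract}
\vspace{0.5cm}

\section{Introduction}

This paper uses the M\'ezard-Parisi theory of diluted spin glasses \cite{Mezard} to settle an old question about random satisfiability. That theory is now rigorous as far as the free energy is concerned. The upper bound is due to Franz and Leone \cite{FL}, see also \cite{PT,SG}. In \cite{finiteRSB}, Panchenko derived the M\'ezard-Parisi ansatz from the cavity equations for finite-RSB asymptotic Gibbs measures, and the matching lower bound was recently proved in \cite{OAI,PMP,PPotts}. The existence of the $K$-sat threshold for all $K$ was proved by Carenini \cite{Carenini}, and the threshold was expressed through the M\'ezard-Parisi formula in \cite{Psat}. However, the formula is an infimum over hierarchies of arbitrary depth, and it is hard to extract lower bounds from it. For $K\geq 3$, the threshold has been located only when $K$ is large, by Ding, Sly and Sun \cite{DSS}.

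The $(2+p)$-sat model of Monasson, Zecchina, Kirkpatrick, Selman and Troyansky \cite{Nature} was introduced to understand how the continuous transition of $2$-sat turns into the discontinuous transition of $3$-sat. A formula with $N$ variables and $\lambda N$ random clauses of length two is typically satisfiable for $\lambda<1$ and unsatisfiable for $\lambda>1$, \cite{CR,Goerdt}. Remarkably, one can add $\Delta N$ clauses of length three without moving this threshold, as long as $\Delta$ stays below some $\Delta_c>0$. The corresponding fraction of long clauses, $p_c=\Delta_c/(1+\Delta_c)$, is called the tricritical point. It also has a computational meaning: by a theorem of Achlioptas, Beame and Molloy \cite{ABM}, the resolution complexity of formulas just above the threshold changes from polynomial to exponential at $p_c$.

Replica symmetric computations in \cite{MZ,Nature} suggested that $p_c\approx 0.41$. Achlioptas, Kirousis, Kranakis and Krizanc \cite{AKKK} proved that $2/5\leq p_c\leq 0.695$, where the lower bound, which corresponds to $\Delta=2/3$, is the limit of the unit clause algorithm. This lower bound was conjectured to be sharp, see \cite{AKKK,ABM}, and the variational computation of Biroli, Monasson and Weigt \cite{BMW} also gave $2/5$. The best rigorous upper bound that we know of, approximately $1/2$, was obtained by Achlioptas and Menchaca-Mendez \cite{AM} by interpolation.

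We will show that $p_c$ is given by a simple scale invariant version of the M\'ezard-Parisi formula, and that it lies strictly between $2/5$ and $0.4064$. We do not have a closed form for it, and the gap above $2/5$ that our proof produces is very small.

\section{Main results}

We begin with the model and with the objects that appear in the formula for $p_c$.

A random $K$-clause on $N$ Boolean variables is the disjunction of $K$ literals on distinct variables, chosen uniformly at random. Let $\Phi_N(\lambda,\Delta)$ be the conjunction of independent random $2$-clauses and $3$-clauses, whose numbers are independent Poisson random variables with the means $\lambda N$ and $\Delta N$. Throughout the paper we will write
$$
\kappa=\frac{3\Delta}{2},
$$
so a given literal belongs, on average, to $\lambda$ short clauses and $\kappa$ long ones. The $(2+p)$-sat formula with the density $c$ is $\Phi_N((1-p)c,pc)$.

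\medskip
\noindent
\textbf{Cascades and hierarchical fields.} Take $r\geq 0$ and $0<\zeta_0<\ldots<\zeta_{r-1}<1$. Let $(v_\alpha)_{\alpha\in\Natural^r}$ be the weights of the Ruelle probability cascades with these parameters (see \cite{Ruelle} or Chapter 2 in \cite{SKmodel}). They are indexed by the leaves of the tree $\{*\}\cup\Natural\cup\ldots\cup\Natural^r$, and for $r=0$ there is only one weight, equal to one. We will write $\la X\ra=\sum_\alpha v_\alpha X_\alpha$. By a \emph{field} we mean an array
$$
x_\alpha=h(\omega_*,\omega_{n_1},\omega_{n_1n_2},\ldots,\omega_{n_1\ldots n_r}),\qquad \alpha=(n_1,\ldots,n_r),
$$
where $h$ is a measurable function and the $\omega$'s are i.i.d. uniform on $[0,1]$, independent of the weights. Superscripts $x^1,x^2,\ldots$ will denote independent copies of the entire array, including the root variable $\omega_*$. A \emph{warning} is a field $a$ with values in $[0,1)$ such that $-\log(1-a_\alpha)$ is bounded by an integrable function of $\omega_*$. One can think of $a_\alpha$ as the probability that a given literal is forced to be false in the state $\alpha$. We will write $a\oplus a'=a+a'-aa'$.

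\medskip
\noindent
\textbf{The cubic functionals.} Given a warning $a$, let
\begin{align}
\NN(a)&=\e\log\bigl\la 1-(a^1\oplus a^2)a^3\bigr\ra-2\,\e\log\bigl\la 1-a^1a^2\bigr\ra,
\label{Ndef}\\
\DD(a)&=-\e\log\bigl\la 1-a^1a^2a^3\bigr\ra,
\label{Ddef}
\end{align}
and define
\begin{equation}
\Delta_*=\inf_{r,\zeta,a}\frac{\NN(a)}{\DD(a)},
\label{Dstar}
\end{equation}
where the infimum is over all cascades and all warnings with $\DD(a)>0$. Our first result identifies the tricritical point.

\begin{theorem}\label{Th1}
(a) If $\Delta\leq\Delta_*$ then, for every $\lambda<1$, the formula $\Phi_N(\lambda,\Delta)$ is satisfiable with high probability. If $\Delta>\Delta_*$ then, for some $\lambda<1$, it is unsatisfiable with high probability.

(b) For every $p\in(0,1)$ there exists $c(p)$ such that, with high probability, the $(2+p)$-sat formula is satisfiable for $c<c(p)$ and unsatisfiable for $c>c(p)$. Moreover, $c(p)\leq 1/(1-p)$, with equality if and only if
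$$
p\leq p_c:=\frac{\Delta_*}{1+\Delta_*}.
$$
\end{theorem}
By monotonicity, part (b) also holds when the numbers of clauses are not random. Our second result disproves the conjecture that $p_c=2/5$.

\begin{theorem}\label{Th2}
We have $2/3<\Delta_*<0.6846$ and, therefore, $2/5<p_c<0.4064$.
\end{theorem}

\medskip
\noindent
\textbf{The M\'ezard-Parisi formula.} Let us state the known result that we will rely on. Let $H_N(\sigma)$ be the number of clauses of $\Phi_N(\lambda,\Delta)$ violated by the assignment $\sigma$. Fix $\beta>0$ and let $\chi=1-e^{-\beta}$. Given a field $x$ with values in $[0,1]$, let
\begin{equation}
W=\prod_{i\leq \pi(\lambda)}(1-\chi x^{i})\prod_{i\leq\pi(\kappa)}(1-\chi x^{i,1}x^{i,2}),
\label{Wdef}
\end{equation}
where $\pi(\lambda)$ and $\pi(\kappa)$ are independent Poisson random variables with the indicated means, and let
\begin{equation}
\PP(x)=\e\log\la W^1+W^2\ra-\lambda\,\e\log\la 1-\chi x^1x^2\ra-2\Delta\,\e\log\la 1-\chi x^1x^2x^3\ra.
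\label{Pdef}
\end{equation}
Call $x$ symmetric if $x=(1+Jm)/2$, where $m$ is a field with values in $[-1,1]$ and $J$ is an independent uniform sign. Then
\begin{equation}
\lim_{N\to\infty}\frac1N\e\log\sum_\sigma e^{-\beta H_N(\sigma)}=\inf\PP(x),
\label{MP}
\end{equation}
with the infimum over all cascades and all symmetric fields. The lower bound in (\ref{MP}) is Theorem 2.3 in \cite{PPotts}, which extends \cite{PMP} and allows several types of clauses. The upper bound is the interpolation of \cite{FL,PT}, in the form given for all $K$ in Section 6.5 of \cite{SG}. It applies to a mixture without change, since each clause length contributes its own error term, whose sign is determined by the convexity of $q^K$ on $[0,\infty)$.

Dividing (\ref{MP}) by $\beta$ and letting $\beta\to\infty$ shows that the ground state energy
$$
e(\lambda,\Delta)=\lim_{N\to\infty}\frac1N\e\min_\sigma H_N(\sigma)
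$$
exists, and that $e(\lambda,\Delta)=0$ if and only if $\inf\PP\geq0$ for all $\beta$. One clause changes the minimum by at most one. Therefore, $e$ is continuous and nondecreasing in both arguments, and $N^{-1}\min H_N\to e(\lambda,\Delta)$ in probability.

\section{General idea of the proof}

The main results will follow from four statements.

\begin{theorem}\label{ThUpper}
If $\Delta>\Delta_*$ then $e(1,\Delta)>0$. Moreover, $\Delta_*<0.6846$.
\end{theorem}

\begin{theorem}\label{ThCavity}
If $2/3\leq\Delta<\Delta_*$ then $e(1,\Delta)=0$.
\end{theorem}

\begin{theorem}\label{ThAlg}
There exists $\Delta>2/3$ such that $e(1,\Delta)=0$.
\end{theorem}

\begin{theorem}\label{ThDel}
If $\lambda<\lambda'<1$ and $e(\lambda',\Delta)=0$ then $\Phi_N(\lambda,\Delta)$ is satisfiable with high probability.
\end{theorem}

\noindent
\textbf{Proof of Theorems \ref{Th1} and \ref{Th2}.} Theorems \ref{ThUpper} and \ref{ThAlg} give Theorem \ref{Th2}. Together with Theorem \ref{ThCavity} and the continuity and monotonicity of $e$, they show that
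\begin{equation}
e(1,\Delta)=0\Longleftrightarrow\Delta\leq\Delta_*.
\label{equiv}
\end{equation}
If $\Delta\leq\Delta_*$ then $e(\lambda',\Delta)=0$ for all $\lambda'<1$ and Theorem \ref{ThDel} applies. If $\Delta>\Delta_*$ then $e(\lambda,\Delta)>0$ for some $\lambda<1$. This proves part (a). For part (b), let $c(p)$ be the largest $c\leq1/(1-p)$ such that $e((1-p)c,pc)=0$. Below $c(p)$, the formula is satisfiable by Theorem \ref{ThDel}. Above $c(p)$, either the ground state energy is positive or the $2$-clauses alone are unsatisfiable. The last claim is (\ref{equiv}).
\qed

\medskip
Theorem \ref{ThUpper} is the easy one. When $\lambda=1$ and only a small fraction $\theta$ of the literals receive a warning, the terms of order $\theta^2$ in the M\'ezard-Parisi functional cancel, and the term of order $\theta^3$ is $\NN-\Delta\DD$.

Theorem \ref{ThCavity} says that nothing is gained by using fields that are not sparse. If the energy were positive, the cavity equations would have a nontrivial approximate solution. We will show that the total warning received by a literal in such a solution satisfies $\NN\leq\Delta\DD$, up to a negligible error, which contradicts (\ref{Dstar}). The difficulty is to control the terms of order four and higher for an arbitrary hierarchy. For this, we will view a warning as a random thinning of a set of replicas, and use that all such thinnings preserve the same infinite measure.

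For Theorem \ref{ThAlg}, recall that at $\lambda=1$ and $\Delta=2/3$ unit propagation is critical to the first order in the number of assigned variables. Consider a chain of $j$ implications that ends in a very large bush. Usually the chain becomes false, which creates about $j$ new unit clauses. Occasionally it becomes true together with the bush, and this rare event creates another $j$ unit clauses on average. If we find the chain in advance and make it false, we pay $j$ instead of $2j$. The gain is temporary, but it can be renewed on shorter and shorter scales until the process becomes subcritical by itself.

The proofs of Theorems \ref{ThAlg} and \ref{ThDel} work directly with finite formulas, so the inequality $p_c>2/5$ does not depend on (\ref{MP}).

\section{Thinning of replicas in the Ruelle probability cascades}\label{SecRPC}

In this section the parameters $r$ and $\zeta$ are fixed. We will use the following invariance property, which goes back to Bolthausen and Sznitman \cite{BS}; see Theorem 4.4 in \cite{SKmodel} and Section 4 in \cite{finiteRSB}. Let $X$ be a field that is bounded given $\omega_*$, and consider the weights $v_\alpha e^{X_\alpha}/\la e^X\ra$. Then, conditionally on $\omega_*$, there is a random relabelling of the tree, preserving the parent-child relationship, after which these weights have the law of $(v_\alpha)$ and are independent of the relabelled variables $\omega$. The relabelled variables are again generated from the root to the leaves, each from a conditional law given its ancestors. In particular, a field remains a field after this operation, although its law changes.

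Let $S$ be a finite nonempty collection of leaves, with repetitions allowed. Its \emph{shape} is its equivalence class under the relabellings of the tree. Define an infinite measure $M$ on shapes by
$$
\int\!\varphi\,dM=\sum_{k\geq1}\frac1k\,\e\sum_{\alpha_1,\ldots,\alpha_k}v_{\alpha_1}\cdots v_{\alpha_k}\,\varphi(\alpha_1,\ldots,\alpha_k).
$$
We will omit $dM$ from the integrals and denote the scalar product and norm in $L^2(M)$ by $(\cdot\,,\cdot)$ and $\|\cdot\|$. The shape with one element is denoted by $\bullet$, and it has measure one. Functions of shapes are always extended by $\varphi(\emptyset)=0$. We will call $\varphi\geq0$ \emph{monotone} if $\varphi(S')\geq\varphi(S)$ whenever $\emptyset\neq S'\subseteq S$.

Given a field $a$ with values in $[0,1]$, let us remove each element $\alpha$ of $S$ with probability $a_\alpha$, independently given $a$, and denote what is left by $S_a$. Let
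$$
T_a\varphi(S)=\e\varphi(S_a),\qquad f_a(S)=\p(S_a=\emptyset)=\e\prod_{\alpha\in S}a_\alpha.
$$
Both are functions of the shape, and $f_a$ is monotone. For independent $a$ and $a'$,
$$
f_{aa'}=f_af_{a'},\qquad T_{a\oplus a'}=T_aT_{a'},\qquad f_{a\oplus a'}=f_a+T_af_{a'}.
$$
Expanding the logarithm gives $\int f_a=-\e\log\la1-a\ra$, which is finite for a warning. Therefore,
\begin{equation}
\NN(a)=(f_a,f_a-T_af_a),\qquad \DD(a)=\int\! f_a^3.
\label{ND}
\end{equation}

\begin{lemma}\label{LemInv}
Let $a$ and $a'$ be independent warnings.
\begin{enumerate}
\item[(i)] We have $\int T_a\varphi=\int\varphi$ for all $\varphi\geq0$. Hence $T_a$ is a contraction of $L^2(M)$, and its adjoint $T_a^*$ is a Markov operator.
\item[(ii)] If $\varphi$ is monotone then $T_a^*\varphi\leq\varphi$.
\item[(iii)] We have $T_{a'}^*f_a=f_{\tilde a}$ for some field $\tilde a$ with values in $[0,1]$, and
$$
f_{\tilde a}(\bullet)=\e\frac{\la a(1-a')\ra}{\la1-aa'\ra}.
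$$
\end{enumerate}
\end{lemma}
\textbf{Proof.} Let $\Pi(w)$ be a Poisson sample of leaves with the intensities $(w_\alpha)$. Since $\int_0^\infty e^{-z}z^{k-1}dz/k!=1/k$,
$$
\int\!\varphi=\e\int_0^\infty\!\varphi\bigl(\Pi(zv)\bigr)\frac{dz}{z},
$$
and the right hand side is not affected if all the weights are multiplied by the same random positive factor. Thinning by $a$ replaces $v_\alpha$ by $v_\alpha(1-a_\alpha)$, so the invariance property gives the identity in (i). The rest of (i) follows from it and the inequality $(T_a\varphi)^2\leq T_a(\varphi^2)$. If $\varphi$ is monotone and $\psi\geq0$ then $(\varphi,T_a\psi)\leq\int T_a(\varphi\psi)=(\varphi,\psi)$, which is (ii).

To compute $(f_a,T_{a'}\psi)$, we thin the same Poisson sample by $a$ and by $a'$, require that $a$ removes everything, and apply $\psi$ to the points kept by $a'$. The points removed by both play no role. The other points form a Poisson sample with the intensities $zv_\alpha(1-a_\alpha a'_\alpha)$, and each of them is removed by $a$ with probability
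$$
\frac{a_\alpha(1-a'_\alpha)}{1-a_\alpha a'_\alpha}.
$$
When all of them are removed by $a$, they are exactly the points kept by $a'$. Apply the invariance property with $X=\log(1-aa')$, and let $\tilde a$ be the above ratio after the relabelling. We get $(f_a,T_{a'}\psi)=(f_{\tilde a},\psi)$, as well as the formula for $f_{\tilde a}(\bullet)$.
\qed

\medskip
Next, let $\nu$ be a finite combination of laws of warnings with nonnegative coefficients, and let
\begin{equation}
A=\int(T_a-I)\,d\nu(a),\qquad g=\int\! f_a\,d\nu(a).
\label{Ag}
\end{equation}
The $\oplus$-sum of a Poisson collection of independent warnings with the intensity $s\nu$ is again a warning, and its thinning operator is $P_s=e^{sA}$. For $s=1$, we denote this warning by $U$ and write $P=P_1$ and $u=f_U$. Since $g(S)$ is the rate at which $S$ becomes empty,
\begin{equation}
u=\int_0^1\!P_sg\,ds.
\label{udef}
\end{equation}
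The following bounds will be our main tool. Their constants do not depend on the cascade.

\begin{lemma}\label{LemQuartic}
For any monotone bounded $\varphi\in L^2(M)$,
\begin{equation}
-2(\varphi,g^3)\leq(\varphi,A^2g)\leq(\varphi,g^3).
\label{Q1}
\end{equation}
In addition,
\begin{equation}
(g,A^2g)\geq0\quad\mbox{and}\quad(g^2,Ag)\leq-\frac23\int\! g^4.
\label{Q2}
\end{equation}
\end{lemma}
\textbf{Proof.} Given $S$, the map $a\to S_a$ turns $\nu$ into a measure $\nu_S$ on the subcollections of $S$, and $g(S)=\nu_S(\{\emptyset\})$. Let us say that $B,C\subseteq S$ are in conflict if they are nonempty and disjoint. Let $d(B)$ be the $\nu_S$-measure of all $C$ in conflict with $B$, and let
$$
d_k(S)=\int\! d(B)^k\,d\nu_S(B).
$$
For nonempty $B$ we have $g(B)=g(S)+d(B)$ and, therefore,
$$
Ag=d_1-g^2,\qquad A(g^2)=2gd_1+d_2-g^3,\qquad A(g^3)=3g^2d_1+3gd_2+d_3-g^4.
$$
The function $d_1$ is the measure of the pairs in conflict. Such a pair stays in conflict after intersection with a third set, unless that set is empty or is in conflict with a member of the pair. Hence $Ad_1\geq-gd_1-2d_2$ and
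\begin{equation}
A^2g=Ad_1-A(g^2)\geq g^3-3gd_1-3d_2.
\label{A2g}
\end{equation}
By Lemma \ref{LemInv}(i), $\int A\psi=0$ for any integrable $\psi$. The choice $\psi=g^3$ gives
$$
\int(3g^2d_1+3gd_2)\leq\int\! g^4,
$$
which implies both inequalities in (\ref{Q2}). Since $\varphi$ is monotone, $A(\varphi g^2)\geq\varphi A(g^2)$, so the choice $\psi=\varphi g^2$ gives $(\varphi,2gd_1+d_2)\leq(\varphi,g^3)$. Together with (\ref{A2g}), this proves the lower bound in (\ref{Q1}). Finally, $A^*\varphi\leq0$ by Lemma \ref{LemInv}(ii), and $A(g^2)\geq-g^3$, so
$$
(\varphi,A^2g)=(A^*\varphi,d_1)-(\varphi,A(g^2))\leq(\varphi,g^3).
$$
This is the upper bound in (\ref{Q1}).
\qed

\section{Sparse fields and the upper bound}

In this section we will prove Theorem \ref{ThUpper}. For replica symmetric fields, an expansion in the fraction of frozen variables appears in \cite{MZ}.

Let $\lambda=1$ and $\Delta>\Delta_*$, and choose a cascade and a warning $a$ such that $\NN(a)<\Delta\DD(a)$. We first convert $a$ into a symmetric field by the zero temperature limit used for survey propagation bounds (see e.g. \cite{DSS}). Given $0<y<\beta$, let $\mu=y/\beta$ and consider the cascade of depth $r+1$ with the parameters $\mu\zeta_0,\ldots,\mu\zeta_{r-1},\mu$. Denote its average by $\la\,\cdot\,\ra'$. The recursive formula for cascade averages (Theorem 2.9 in \cite{SKmodel}) gives
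\begin{equation}
\mu\,\e\log\la X\ra'=\e\log\bigl\la\e'X^\mu\bigr\ra,
\label{rescale}
\end{equation}
where $\e'$ is the expectation in the variables at the last level.

Fix $\theta\in(0,1/2)$. With probability $1-2\theta$, let $m\equiv0$. With probability $2\theta$, let $m_{\alpha n}$ be conditionally independent Bernoulli random variables with the means $a_\alpha$. This choice is made at the root. Let $x=(1+Jm)/2$. Each of the factors $1-\chi\prod x^i$ in (\ref{Wdef}) and (\ref{Pdef}) equals $e^{-\beta}$ if all its arguments are equal to one, and belongs to $[1/2,1]$ otherwise. Let us use (\ref{rescale}), and let $\beta\to\infty$ and then $y\to\infty$. The $\mu$th power of such a factor becomes the indicator that some argument is not equal to one, and $(W^1+W^2)^\mu$ becomes the indicator that this holds for all the factors in $W^1$ or for all the factors in $W^2$. By dominated and monotone convergence,
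\begin{equation}
\lim_{y\to\infty}\lim_{\beta\to\infty}\mu\PP(x)=-\|u\|^2+\theta^2\|f_a\|^2+2\Delta\theta^3\DD(a),
\label{hardlimit}
\end{equation}
where $u$ is given by (\ref{udef}) for $\nu=\theta\,{\rm Law}(a)+\kappa\theta^2\,{\rm Law}(a^1a^2)$. As $\theta\to0$,
$$
u=\theta f_a+\kappa\theta^2f_a^2+\frac{\theta^2}{2}(T_af_a-f_a)+O(\theta^3)
$$
in $L^2(M)$. By (\ref{ND}), the right hand side of (\ref{hardlimit}) equals
$$
\theta^3\bigl(\NN(a)-\Delta\DD(a)\bigr)+O(\theta^4),
$$
which is negative for small $\theta$. This means that $\PP(x)<0$ for some $\beta$, so $e(1,\Delta)>0$.

\medskip
It remains to estimate $\Delta_*$. Take $r=0$ and $a=1-e^{-Bh}$, where $h\geq0$ is a bounded random variable, and let $B\to\infty$. If $h_1\leq h_2\leq h_3$ are the order statistics of three independent copies $h,h',h''$ then $\DD(a)/B\to\e h_1$ and
$$
\frac{\NN(a)}{B}\to\e\bigl(2\min(h,h')-\min(h+h',h'')\bigr)=\frac23\e h_1+\frac13\e(h_1+h_2-h_3)_+.
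$$
Let $Y$ have the density $\phi(z)=z^{-4/3}/3$ on $[1,\infty)$ and let $h=Y\I(Y\leq L)$. The minimum of three copies of $Y$ has the density $z^{-2}$ and, given that it equals $z$, the other two are independent copies of $zY$. Therefore, as $L\to\infty$,
$$
\e h_1=\log L+O(1),\qquad\e(h_1+h_2-h_3)_+\leq\e(1-|Y-Y'|)_+\log L.
$$
By the Cauchy-Schwarz inequality, $\int_1^\infty\phi(z)\phi(z+s)\,dz\leq(1+s)^{-5/6}/15$, so
$$
\e(1-|Y-Y'|)_+\leq\frac{2}{15}\int_0^1\!\frac{1-s}{(1+s)^{5/6}}\,ds
=\frac{2}{15}\Bigl(12(2^{1/6}-1)-\frac67(2^{7/6}-1)\Bigr)<0.0537.
$$
We get $\Delta_*\leq2/3+0.0179<0.6846$, and Theorem \ref{ThUpper} is proved.
\qed

\section{Cavity equations below the tricritical point}

We will now prove Theorem \ref{ThCavity}. Let $\lambda=1$ and $2/3\leq\Delta<\Delta_*$. By Theorem \ref{ThUpper},
\begin{equation}
1\leq\kappa\leq1.027.
\label{kappa}
\end{equation}
Fix $\beta$ and a cascade, and let $\tau(S)=\chi^{|S|}$, so that $\int\tau=\beta$. Given any field $x$ with values in $[0,1]$, not necessarily symmetric, let $f=f_x$ and
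$$
\nu={\rm Law}(\chi x)+\kappa\,{\rm Law}(\chi x^1x^2).
$$
In the notation of Section \ref{SecRPC}, we have $g=\tau(f+\kappa f^2)$ and $U=1-W$. Since $W^1+W^2\geq1-U^1U^2$,
$$
-\PP(x)\leq\EE(x):=\|u\|^2-\int\!\tau(f^2+2\Delta f^3).
$$
Thus, it is enough to show that $\EE\leq0$. By (\ref{udef}), $\|u\|\leq\|g\|\leq 3\sqrt{\beta}$ and
\begin{equation}
\EE(x)\leq\|g\|^2-\int\!\tau f^2\leq4\int\!\tau f^3.
\label{Ebound}
\end{equation}
In particular, $\sup\EE$ is finite. Suppose that it is positive, and consider a sequence of fields along which $\EE$ converges to the supremum. In the rest of the section, $o(1)$ refers to this sequence. Let
$$
b=P^*u.
$$
By Lemma \ref{LemInv}, $b\leq u$ and $b=f_{\tilde x}$ for some field $\tilde x$. This field is the cavity update of $x$, and the cavity equations say that $b=f$. The following lemma contains what we need from them.

\begin{lemma}\label{LemCavity}
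There are functions $\eps\geq0$, uniformly bounded and with $\|\eps\|=o(1)$, such that $g\leq b+\kappa b^2+\eps$. Moreover,
$$
\limsup\,\sup_Sb(S)\leq0.021\quad\mbox{and}\quad\liminf\int\! u^3>0.
$$
\end{lemma}
\textbf{Proof.} Let $x_s$ be equal to $\tilde x$ with probability $s$ and to $x$ otherwise, with the choice made at the root. Then $f_{x_s}=f+s(b-f)$. The thinning operators commute, so a variation $\dot g$ of $g$ produced by a variation of $\nu$ changes $u=1-P1$ by $P\dot g$, and changes $\|u\|^2$ by $2(b,\dot g)$. Here $\dot g=\tau(1+2\kappa f)(b-f)$ and, since $6\Delta=4\kappa$,
$$
\frac{d}{ds}\EE(x_s)\Big|_{s=0}=2\int\!\tau(1+2\kappa f)(b-f)^2.
$$
Each term of $\EE$ is the expectation of a function of a fixed or Poisson number of independent copies of the field, and this function is bounded by $\beta$ times the number of copies. Hence the second derivative of $\EE(x_s)$ is bounded uniformly in $x$ and $s$. Along a maximizing sequence we must then have
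$$
\int\!\tau(b-f)^2=o(1).
$$
This gives the first claim with $\eps=4\tau|b-f|$. By (\ref{Ebound}) and $b\leq u$, it also gives the last claim.

Since $b$ is monotone, its maximum is $q=b(\bullet)$. By Lemma \ref{LemInv}(iii) and the symmetry between $U^1$ and $U^2$,
$$
1-2q=\e\frac{\la W^1W^2\ra}{\la1-U^1U^2\ra}\geq\e\la W^1W^2\ra=e^{-2g(\bullet)}.
$$
Since $\eps(\bullet)\leq\|\eps\|$, any limit point of $q$ satisfies
$$
2q+2q^2+\frac83q^3\leq-\log(1-2q)\leq2q+2\kappa q^2.
$$
By (\ref{kappa}), this implies that $q\leq3(\kappa-1)/4\leq0.021$.
\qed

\medskip
The next inequality does not use the cavity equations. It is the place where all the higher order terms are controlled.

\begin{lemma}\label{LemMain}
We have
$$
\frac32\,\NN(U)\leq(u,g-b)+0.602\,(u,g^3).
$$
\end{lemma}
\textbf{Proof.} Let $\psi(s)=(u,P_sg)$ and $\Gamma=(u,g^3)$. By Lemma \ref{LemInv}, the function $P_s^*u$ is monotone and bounded by $u$. Since $\psi''(s)=(P_s^*u,A^2g)$, the inequality (\ref{Q1}) gives
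\begin{equation}
-2\Gamma\leq\psi''(s)\leq\Gamma.
\label{psibounds}
\end{equation}
Let $I_k=\int_k^{k+1}\psi(s)\,ds$, which equals $(u,P^ku)$ by (\ref{udef}). Then $\NN(U)=I_0-I_1$ and $(u,g-b)=\psi(0)-I_1$. Integrating by parts twice,
\begin{equation}
(u,g-b)-\frac32\,\NN(U)=\psi(0)-\frac32I_0+\frac12I_1=\int_0^3\!k_1(s)\psi''(s)\,ds,
\label{kernel1}
\end{equation}
where $k_1(s)$ equals $s-3s^2/4$, $(2-s)^2/4$ and $0$ on the intervals $[0,1]$, $[1,2]$ and $[2,3]$. Let us also apply Lemma \ref{LemQuartic} to the measure ${\rm Law}(U)$, for which $A$ and $g$ become $P-I$ and $u$. The first inequality in (\ref{Q2}) gives
\begin{equation}
0\leq I_0-2I_1+I_2=\int_0^3\!k_2(s)\psi''(s)\,ds,
\label{kernel2}
\end{equation}
where $k_2(s)$ equals $s^2/2$, $3/4-(s-3/2)^2$ and $(3-s)^2/2$ on the same intervals.

The integrals of $k_1$ and $k_2$ are $1/3$ and $1$, so $k=k_1-k_2/10$ has the integral $7/30$. This function is nonnegative on $[0,1]$ and, using $k_2\leq3/4$ on $[1,2]$,
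$$
\int_0^3\!k_-\,ds\leq\int_0^1\!\Bigl(\frac{3}{40}-\frac{z^2}{4}\Bigr)_{\!+}dz+\frac1{60}=\frac{\sqrt{0.3}}{20}+\frac1{60}<0.045.
$$
By (\ref{kernel2}) and (\ref{psibounds}), the quantity in (\ref{kernel1}) is at least
$$
\int_0^3\!k\psi''\,ds\geq-\Gamma\int_0^3(2k+3k_-)\,ds\geq-\Bigl(\frac7{15}+0.135\Bigr)\Gamma\geq-0.602\,\Gamma,
$$
as claimed.
\qed

\medskip
\noindent
\textbf{Proof of Theorem \ref{ThCavity}.} Since $P^*$ is a Markov operator, $b^2\leq P^*(u^2)$. The second inequality in (\ref{Q2}), again for the measure ${\rm Law}(U)$, gives
$$
(u,b^2)\leq(Pu,u^2)\leq\int\! u^3-\frac23\int\! u^4.
$$
By Lemma \ref{LemCavity}, $(u,g-b)\leq\kappa(u,b^2)+o(1)$. The same lemma shows that, eventually, $g\leq1.025\,u+\eps$ and, therefore,
$$
0.602\,(u,g^3)\leq0.65\int\! u^4+o(1).
$$
Since $2\kappa/3>0.65$, Lemma \ref{LemMain} implies that
$$
\NN(U)\leq\frac{2\kappa}{3}\int\! u^3+o(1)=\Delta\DD(U)+o(1).
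$$
On the other hand, $U$ is a warning, so $\NN(U)\geq\Delta_*\DD(U)$, and $\DD(U)$ stays away from zero by Lemma \ref{LemCavity}. This contradicts $\Delta<\Delta_*$. Hence $\PP\geq0$ for all $\beta$, all cascades and all fields, and $e(1,\Delta)=0$.
\qed

\section{Unit propagation on a random tree}\label{SecTree}

In this section we prepare for the proof of Theorem \ref{ThAlg}. Consider a finite rooted tree whose vertices are literals, and in which each vertex implies its children. Given a small $\gamma>0$, let
\begin{equation}
\rho(s)=1-(1-\gamma)e^{-2s},\qquad\mbox{so that}\qquad\gamma\leq\rho(s)\leq\gamma+2s.
\label{rho}
\end{equation}
At time $s=0$ all the vertices are unassigned. Each vertex has two independent Poisson clocks, a true clock with the rate $1$ and a false clock with the rate $\rho(s)$. When the true clock of an unassigned vertex rings, this vertex and its descendants become true. When its false clock rings, this vertex and its ancestors become false. Rings at assigned vertices are ignored. These rules never violate an implication.

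Let $Z(s)$ be the number of unassigned vertices, and let $J(s)$ be the number of pairs $(v,w)$ of unassigned vertices such that $w$ is equal to $v$ or is a descendant of $v$. For such a pair, the whole path from $v$ to $w$ is unassigned. Vertices become true at the total rate $J$ and false at the total rate $\rho J$. The effect of the tree on the rest of the formula will be measured by
$$
X(s)=2\rho(s)J(s)-2Z(s).
$$
First, we show that a random tree has no effect on average. Let $T$ be a Galton-Watson tree whose offspring distribution is Poisson with the mean $1-\gamma$.

\begin{lemma}\label{LemNeutral}
For the tree $T$ we have $\e X(s)=0$ for all $s\geq0$.
\end{lemma}
\textbf{Proof.} Let $q(s)$ and $q_-(s)$ be the probabilities that the root is unassigned and false. The root is unassigned if and only if its clocks have not rung and none of its children is false in the process restricted to the subtree of that child. Therefore,
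$$
q(s)=\exp\Bigl(-s-\int_0^s\!\rho-(1-\gamma)q_-(s)\Bigr).
$$
The root can become true only by its own clock, so $q'+q_-'=-q$. These two equations give $q'=-q-\rho q/(1-(1-\gamma)q)$, whose unique solution with $q(0)=1$ is $q=e^{-2s}$. By Poisson thinning, given that the root is unassigned, the unassigned vertices form a Galton-Watson tree with the offspring mean $(1-\gamma)q=1-\rho$, and its expected size is $1/\rho$.

Any other vertex $v$ is unassigned if and only if it is unassigned in the process restricted to its subtree, and no ancestor of $v$ is true in the process with this subtree removed. These two processes are independent. Hence, given that $v$ is unassigned, the expected number of pairs $(v,w)$ counted in $J$ is again $1/\rho$. Summing over $v$ gives $\e J=\e Z/\rho$.
\qed

\medskip
Next, we describe the trees on which we can do better. Fix $H\geq100$ and let
\begin{equation}
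j=\lceil H/\gamma\rceil,\qquad n=H^2/\gamma^2.
\label{jn}
\end{equation}
We will call a tree a \emph{broom} if its size is between $n$ and $1.01n$ and it contains a path of $j$ vertices starting from the root, the \emph{handle}, with two properties. The last vertex of the handle has at least $0.9n$ descendants, and any descending path disjoint from the handle has at most $1/\gamma$ vertices.

\begin{lemma}\label{LemBroom}
There exists $\pi_H\in(0,1)$ such that, for all small enough $\gamma$, the tree $T$ is a broom with probability at least $\pi_H\gamma$.
\end{lemma}
\textbf{Proof.} We have $\p(|T|=k)=e^{-(1-\gamma)k}((1-\gamma)k)^{k-1}/k!$. By Stirling's formula, the probability that $n\leq|T|\leq1.01n$ is at least $\gamma$ times a positive constant depending on $H$. Given its size $k$, the tree $T$ has the same law as the critical Poisson tree conditioned on this size. By the theorem of Aldous \cite{Aldous}, its contour function, parametrized by $[0,1]$ and divided by $2\sqrt k$, converges in law to the standard Brownian excursion. The support of the excursion consists of all nonnegative continuous functions vanishing at the endpoints.

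Consider the function that increases linearly from $0$ to $H+1/2$ on $[0,0.01]$, stays constant on $[0.01,0.99]$ and decreases linearly to $0$ on $[0.99,1]$. With probability bounded away from zero, uniformly over $k\in[n,1.01n]$ and small $\gamma$, the contour function multiplied by $\gamma$ is within $0.1$ of this trapezoid. On this event, all the vertices visited during $[0.01,0.99]$ have a common ancestor at the depth $j-1$, and there are more than $0.9n$ of them. Take the path to this ancestor as the handle. The subtrees below it have height at most $0.7/\gamma$. Any other subtree attached to the handle is traversed while the trapezoid is monotone, so its height is at most $0.2/\gamma$.
\qed

\medskip
To \emph{cut} a broom means to make its handle false at time zero. Let $X^{\rm cut}$ denote the quantity $X$ for the process that starts in this way.

\begin{lemma}\label{LemCut}
For any broom and all $s\geq 0$,
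$$
\e X^{\rm cut}(s)-\e X(s)\leq9n-1.8\,j\gamma n\,e^{-1.05\gamma ns}\,\I(s\leq\gamma/100).
$$
\end{lemma}
\textbf{Proof.} A given path of $k$ vertices is unassigned with probability at most $e^{-ks}$. In the cut broom, the number of pairs with a given lower vertex therefore has the mean at most $\min(1/\gamma,1/s)$. By (\ref{rho}), $\e X^{\rm cut}(s)\leq6\cdot1.01n$.

In the broom that is not cut, there are at least $0.9jn$ pairs $(v,w)$ with $v$ on the handle and $w$ below its last vertex. Such a pair is unassigned if no false clock in the tree has rung and no true clock on the path from the root to $w$ has rung. Up to the time $\gamma/100$, the total rate of these clocks is at most
$$
1.01n\cdot1.02\gamma+j+1/\gamma\leq1.05\gamma n.
$$
It remains to use $\rho\geq\gamma$ and $Z\leq1.01n$.
\qed

\section{An algorithm that goes beyond $2/3$}

We will now prove Theorem \ref{ThAlg}. We choose a large constant $H$ and then small constants $\delta,t_1,\eps,\eta$, in this order, each small enough in terms of the previous ones. The constants in $O(\cdot)$ will depend only on $H$ unless stated otherwise. Let
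$$
\kappa=1+\eta,\qquad\lambda=1-t_0,
$$
where $t_0\in(0,t_1/2)$ is arbitrary. We will show that $e(\lambda,\Delta)=0$. Since $\eta$ does not depend on $t_0$, the theorem will follow by continuity.

We first define a random process that assigns the variables without looking at any formula. Then we couple it with the formula in such a way that almost every unit clause is satisfied by a ring of one of the clocks. Without the trees, this is a version of the unit clause algorithm analyzed in \cite{CF,AKKK}.

\medskip
\noindent
\textbf{The assignment process.} Time $t$ runs up to a large $t_2$ and is divided into steps of a small length $h$. At the beginning all the variables are \emph{free}. Each literal of a free variable has a clock with the rate $1$. The first ring makes that literal true, and the variable is no longer free. At the end of each step that ends at a time $t\in[t_0,t_1]$, we let
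$$
\gamma=\gamma(t)=H^{3/2}t
$$
and plant $\lfloor2N\eps\gamma h\rfloor$ independent copies of the tree $T$ from Section \ref{SecTree}. Their vertices are literals of distinct free variables, which then stop being free. By Lemma \ref{LemBroom}, we can toss a coin for each broom and cut some of them, so that each tree is cut with probability exactly $\pi_H\gamma$. A tree planted at time $t'$ then evolves as in Section \ref{SecTree}, with its own time $s=(1+\delta)(t-t')$.

We will divide all counts by $2N$. Let $F$, $m$ and $y$ denote the normalized numbers of false literals, unassigned tree vertices and literals of free variables, so that
$$
y=1-2F-2m.
$$
Let $E$ be the normalized sum of $2\rho J$ over all trees. By the law of large numbers, these quantities have deterministic limits as $N\to\infty$, which we denote by the same letters. We will write sums over the planting times as integrals. This causes errors that vanish as $h\to0$, and they will be absorbed by the strict inequalities in Lemma \ref{LemRates} below. In this notation, cutting makes vertices false at the rate
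$$
w(t)=\eps\pi_H\gamma^2j\,\I(t_0\leq t\leq t_1),
$$
which on $[t_0,t_1]$ is between $\eps\pi_HH^{5/2}t$ and twice this value. Let $\bar t=\min(t,t_1)$. The mean size of a tree is $1/\gamma$, so
\begin{equation}
m\leq\eps\bar t,\qquad e^{-2t}-2\eps\bar t\leq y\leq e^{-2t}.
\label{my}
\end{equation}
The gain from cutting the brooms is expressed by the next lemma.

\begin{lemma}\label{LemGain}
For all $t$ we have $E+w=O(\eps\bar t\,)$. For $t\in[2t_0,t_1]$,
$$
E-2m\leq-\frac32\,w.
$$
\end{lemma}
\textbf{Proof.} The difference $E-2m$ is the normalized sum of $X$ over all trees. By Lemma \ref{LemNeutral}, it would be zero if no trees were cut. Brooms are cut at the rate $\eps\pi_H\gamma^2$, so we need to integrate the bound of Lemma \ref{LemCut} against $\eps\pi_H\gamma(t')^2dt'$. By (\ref{jn}), the term $9n$ contributes at most $9\eps\pi_HH^2\bar t$. This proves the first claim and, for $t\in[2t_0,t_1]$, this contribution is at most $9H^{-1/2}w(t)$.

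In the negative term we keep only $t'\in[t-H^{-1/4}t,t]$. On this interval, $s\leq\gamma/100$, the ratio $w(t')/w(t)$ is close to one for large $H$, and $\gamma n=H^{1/2}/t'$. Therefore,
$$
\int_{t-H^{-1/4}t}^t1.8\,w(t')\frac{H^{1/2}}{t'}\exp\Bigl(-1.05(1+\delta)H^{1/2}\,\frac{t-t'}{t'}\Bigr)dt'\geq1.6\,w(t)
$$
for large $H$ and small $\delta$, because $1.8/1.05>1.7$. This proves the second claim.
\qed

\medskip
\noindent
\textbf{Coupling with the formula.} The numbers of copies of different clauses in $\Phi_N$ are independent Poisson random variables. Up to factors $1+O(1/N)$, which we omit, their means are $\lambda/(2N)$ for $2$-clauses and $2\kappa/(2N)^2$ for $3$-clauses. Let us give each $2$-clause an independent label, uniform on $[0,\lambda]$. We will reveal the formula gradually, so the part that has not been examined always remains Poisson. Some clauses will be \emph{abandoned}, which means that we ignore them and count them as violated.

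The trees are grown from arbitrary free literals, one vertex at a time. To find the children of a vertex $a$, we reveal all the clauses $\neg a\vee v$ such that $v$ is a free literal and the label exceeds
$$
k_a=\lambda-\frac{1-\gamma}{y},
$$
where $y$ is the current normalized number of free literals. By (\ref{my}), $k_a\geq0$. The number of such clauses is Poisson with the mean $1-\gamma$, and their literals $v$ become the children of $a$. If a variable is repeated among them, we abandon the extra clause and use any other free literal as the child. The expected number of these events is bounded in $N$. Thus, the trees have the required law, and their edges are never violated.

At the end of each step, we abandon all unrevealed clauses that contain two variables which were assigned or put into trees during this step.

At the beginning of each step, for each unassigned literal $v$, we reveal all the remaining clauses that contain $v$ and whose other literals are all false. We will call them the \emph{demands} on $v$. In each of them, one of the false literals was assigned in the preceding step, since otherwise it would have been revealed earlier. Given the past, the numbers of demands on different literals are independent and Poisson. To each literal there corresponds a clock that tries to make it true; for a tree vertex $a$, these are the true clock for $a$ and the false clock for $\neg a$. Suppose that the mean number of demands on each literal is smaller than the mean number of rings of its clock in the current step. Then we can turn each demand into a ring at a random time, add independent rings, and obtain exactly the clocks of the assignment process. It remains to check this condition.

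\begin{lemma}\label{LemRates}
If $h$ is small enough then, with high probability, the above condition holds at every step.
\end{lemma}
\textbf{Proof.} By induction on the steps, we can compute the means using the limits $F,m,y$ and $E$. The mean number of demands on $v$ is the integral, over the preceding step, of a certain rate. We will show that this rate is smaller than the rate of the clock, with a margin that does not depend on $h$.

The $3$-clauses contribute at most $(\kappa F^2)'=2\kappa FF'$ to the rate. For the $2$-clauses, each literal that becomes false is counted with the weight equal to the length of the unexamined range of labels for its clause with $v$. This weight is at most $\lambda$. For a clause that consists of $\neg a$ and a literal that was free when $a$ was explored, it is at most $k_a$.

For a tree planted at time $t'$, let $\bar k=1-(1-\gamma)e^{2t'}\in[0,\gamma]$. By (\ref{my}), $k_a\leq\bar k$ for all its vertices, while
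$$
\rho\geq1-(1-\bar k)e^{-2t}\geq(1-\gamma)(\bar k+1-e^{-2t}).
$$
Since $2F\leq1-e^{-2t}+2\eps\bar t$, our choice of the constants ensures that
\begin{equation}
k_a+2\kappa F\leq(1+\delta/2)\rho\quad\mbox{and}\quad\rho\geq\bar t.
\label{krho}
\end{equation}
By Lemma \ref{LemGain}, tree vertices are assigned at the rate $O(E/\bar t+w)=O(\eps)$, so $F'=y+O(\eps)$. We will also use that
\begin{equation}
(\lambda+2\kappa F)y\leq1+2\eta F-4F^2-2m-t_0y.
\label{bulk}
\end{equation}
There are three kinds of literals to consider.

\smallskip
(i) For a tree vertex $a$, the rate of demands is at most $(\lambda+2\kappa F)F'\leq1+\eta+O(\eps)$. This is smaller than the rate $1+\delta$ of its true clock.

\smallskip
(ii) Consider the negation $\neg a$ of a tree vertex. Its clauses with the variables that were assigned or planted in the step when $a$ was planted have been abandoned. Otherwise, a free literal that becomes false has the weight at most $k_a$, the negation of a tree vertex $a'$ has the weight at most $\max(k_a,k_{a'})$, and a tree vertex has the weight at most $1$. By (\ref{krho}) and Lemma \ref{LemGain}, the rate of demands is at most
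$$
(k_a+2\kappa F)F'+O(E+w)\leq\bigl(1+\delta/2+O(\eps)\bigr)\rho.
$$
This is smaller than the rate $(1+\delta)\rho$ of the false clock.

\smallskip
(iii) The main case is that of a free literal, where we need to show that the rate $R$ of demands is less than $1$. Including the $3$-clauses, a tree vertex $a$ that becomes true contributes at most $k_a+2\kappa F$, and any other assignment contributes at most $\lambda+2\kappa F$. For $t\leq t_1$ we have $\lambda+2\kappa F\leq1+\delta/2$ and $y\geq1/2$. The vertices of a tree become true at the rate $(1+\delta)J$ and false at the rate $(1+\delta)\rho J$, so (\ref{krho}) and (\ref{bulk}) give
\begin{align*}
R&\leq(\lambda+2\kappa F)y+(1+2\delta)(E+w)\\
&\leq1-\frac{t_0}{2}+2\eta F+(E-2m+w)+2\delta(E+w).
\end{align*}
For $t\leq2t_0$, the last three terms are $O((\eta+\eps)t_0)$, so $R\leq1-t_0/4$. For $2t_0\leq t\leq t_1$, Lemma \ref{LemGain} bounds their sum by
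$$
-\frac12\eps\pi_HH^{5/2}t+O(\eta t)+O(\delta\eps t),
$$
which is negative. Notice that all three terms here are proportional to $t$, and this is why $\eta$ can be chosen independently of $t_0$. Finally, for $t\geq t_1$ we have $F\geq t_1/2$, and (\ref{bulk}) gives $R\leq1+\eta-t_1^2+O(\eps)<1$.
\qed

\medskip
\noindent
\textbf{Proof of Theorem \ref{ThAlg}.} Let us run the coupled process up to time $t_2$, assign the remaining variables arbitrarily, and count the violated clauses. Let $C$ denote constants that may depend on all the parameters except $h$ and $N$.

Each variable is assigned at the rate at least one, so about $e^{-t_2}N$ or fewer variables are left at time $t_2$. With high probability, any set of this size meets at most $o_{t_2}(1)N$ clauses, where $o_{t_2}(1)\to0$ as $t_2\to\infty$. In each step, at most $ChN$ variables are assigned or planted, so on average at most $Ch^2N$ clauses are abandoned.

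Consider any other violated clause. It is not an edge of a tree, and its variables were assigned in different steps. Hence it became a demand on its last literal, and the corresponding ring was ignored. This requires an earlier ring during the same step, at the same free variable or in the same tree. The second moments of the tree sizes are bounded by $C$, so the expected number of such pairs of rings is at most $Ch^2N$ per step.

Summing over the steps, we get $e(\lambda,\Delta)\leq o_{t_2}(1)+Ch$. It remains to let $h\to0$ and then $t_2\to\infty$.
\qed

\section{Removing the last violated clauses}

Finally, we prove Theorem \ref{ThDel}. We follow the deletion argument of \cite{OAI3}, as presented in \cite{Psat}. The comparison of short clauses with batches of longer ones goes back to Friedgut \cite{Friedgut} and was used quantitatively in \cite{Carenini}. In the presence of $2$-clauses, these arguments by themselves lead to the borderline exponent $1$ in Lemma \ref{LemTail} below. We will improve the exponent using that $\lambda'<1$.

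Let all the $3$-clauses be present at time zero, and let the $2$-clauses arrive with the rate one during $[0,\lambda'N]$. Given $k\geq0$, a \emph{solution} is a partial assignment that leaves at most $k$ variables blank and satisfies all the clauses with no blank variables. For a process $\Phi$ of this type, let $T_k(\Phi)$ be the first time when there are no solutions, or $\lambda'N$ if this does not happen. Let $\Phi^v$ be the process without the variable $v$ and its clauses. Constants $C$ will depend only on $\lambda'$ and $\Delta$.

\begin{lemma}\label{LemTail}
For all $k$, $v$ and $z\geq1$, we have $\p\bigl(T_k(\Phi^v)-T_k(\Phi)>z\bigr)\leq Cz^{-5/4}$.
\end{lemma}
\textbf{Proof.} Let $L\leq N$ be a large integer. Consider first the restriction $\Psi$ of our process to a fixed set of at least $N/2$ variables. Let us say that a set of partial assignments survives a collection of clauses if one of its members satisfies them in the above sense. Call the set \emph{robust} if it survives $L$ random $2$-clauses with probability at least $1/2$. We claim that, for a robust set,
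\begin{enumerate}
\item[(a)] $i$ random $2$-clauses kill it with probability at most $Ci/L$;
\item[(b)] $i$ random clauses of given lengths, one or two, kill it with probability at most $Ci/\sqrt L$.
\end{enumerate}
If a batch of $i\leq L$ random $2$-clauses kills the set with probability $q$ then $(1-q)^{\lfloor L/i\rfloor}\geq1/2$, which gives (a). For (b), let $\ell=\lfloor\sqrt L\rfloor$. Given any nonempty set, let $b\leq1/2$ be the fraction of literals that are false in all its members. A unit clause kills this set with probability $b$. If $b>4/\ell$ then $\ell$ random $2$-clauses kill it with probability at least $1-e^{-\ell b^2/2}\geq1-e^{-2b}\geq b$. Conditioning on the other clauses, we see that replacing one unit clause by $\ell$ random $2$-clauses increases the survival probability by at most $4/\ell$. Hence a robust set survives $\lfloor\ell/16\rfloor$ clauses of lengths one or two with probability at least $1/4$, and (b) follows in the same way as (a).

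Consider the first time when the set of solutions of $\Psi$ is not robust, truncated at $\lambda'N$. After this stopping time, each new batch of $L$ clauses kills that set with probability more than $1/2$, independently. Therefore, outside of an event of probability $L^{-2}$, the time $T_k(\Psi)$ exceeds the stopping time by at most $L'=CL\log L$. Let $\Xi$ be an independent collection of clauses added at time zero. Outside of the same event, the inequality
\begin{equation}
T_k(\Psi)-T_k(\Psi+\Xi)>L'
\label{harm}
\end{equation}
implies that $\Xi$ kills the last robust set of solutions of $\Psi$.

Now let $\Psi=\Phi^v$. Give $v$ one of its two values, and let $\Xi$ consist of what remains of the clauses of $v$, up to time $\lambda'N$, that this value does not satisfy. This is a Poisson collection of random clauses of lengths one and two, with a bounded mean. Let $Q$ be the conditional probability of (\ref{harm}) given $\Phi^v$. The collections for the two values of $v$ are independent, so
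\begin{equation}
\p\bigl(T_k(\Phi^v)-T_k(\Phi)>L'\bigr)\leq\e Q^2\leq\frac{C}{\sqrt L}\,\e Q+\frac{1}{L^2},
\label{Qsquare}
\end{equation}
where the second inequality follows from (b).

To estimate $\e Q$, let $\cal A$ be the set of literals implied by the unit clauses in $\Xi$ through all the $2$-clauses of $\Phi^v$ up to time $\lambda'N$. Its exploration is dominated by a subcritical branching process, so $\e|{\cal A}|^2\leq C$. With probability at least $1-C/N$, the set $\cal A$ has at most $N/4$ elements and contains no complementary pair, no $3$-clause contains two of its variables, and no $2$-clause of $\Xi$ contains any of them. On this event, let us make $\cal A$ true. This satisfies the unit clauses in $\Xi$ and all the $2$-clauses that meet the variables of $\cal A$. What remains is the restriction $\Psi'$ of the process to the other variables, which has not been examined, and a collection $\Xi'$ of independent random $2$-clauses on these variables with $\e|\Xi'|\leq C$. Clearly,
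$$
T_k(\Phi^v)\leq T_k(\Psi')\quad\mbox{and}\quad T_k(\Phi^v+\Xi)\geq T_k(\Psi'+\Xi').
$$
Thus, (\ref{harm}) for $(\Phi^v,\Xi)$ implies (\ref{harm}) for $(\Psi',\Xi')$, and (a) gives $\e Q\leq C/L$. By (\ref{Qsquare}), the difference $T_k(\Phi^v)-T_k(\Phi)$ exceeds $CL\log L$ with probability at most $CL^{-3/2}$. Since this difference is at most $N$, the lemma follows.
\qed

\medskip
\noindent
\textbf{Proof of Theorem \ref{ThDel}.} Let us write $T_k=T_k(\Phi)$. If $T_{k+1}>T_k$ then a partial assignment that lasts until $T_{k+1}$ has exactly $k+1$ blank variables, and $T_k(\Phi^v)\geq T_{k+1}$ for each of them. By Lemma \ref{LemTail},
$$
\p(T_{k+1}-T_k>z)\leq\frac{CN}{k+1}\,z^{-5/4}
\quad\mbox{and, hence,}\quad
\e(T_{k+1}-T_k)\leq C\Bigl(\frac{N}{k+1}\Bigr)^{4/5}.
$$
Summing over $k$, we get $\e(T_{\lfloor\eps N\rfloor}-T_0)\leq C\eps^{1/5}N$ for any $\eps>0$. If $e(\lambda',\Delta)=0$ then, with high probability, some assignment violates at most $\lfloor\eps N\rfloor$ clauses at time $\lambda'N$. Leaving one variable in each of them blank shows that $T_{\lfloor\eps N\rfloor}=\lambda'N$. By Markov's inequality,
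$$
\limsup_{N\to\infty}\p(T_0\leq\lambda N)\leq\frac{C\eps^{1/5}}{\lambda'-\lambda}.
$$
Since $\eps$ is arbitrary, $\Phi_N(\lambda,\Delta)$ is satisfiable with high probability.
\qed

\end{document}
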